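\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bn}{\mathbb{N}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Pj}{\mathcal{P}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\win}{\operatorname{win}}

\begin{document}

\title[Abelian invariants for irreducible representations]{Complete abelian invariants for irreducible representations of Cuntz algebras and of all separable $C^*$-algebras}
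\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an infinite word over $\bz_N$ to each irreducible representation of the Cuntz algebra $\OO_N$, in a Borel way. Two representations are unitarily equivalent exactly when the difference of their words lies in a fixed Polishable subgroup of the Cantor group. The same subgroup works for every separable $C^*$-algebra, so all unitary duals embed in a single quotient of a compact abelian group. The proof rests on a method for splicing chains of excising projections. We obtain complete invariants of this kind for irreducible representations of locally compact groups, for irreducible operators, and for factor representations up to quasi-equivalence.
\end{abstract}
\maketitle \tableofcontents

\section{Introduction}

A representation of the Cuntz algebra $\OO_N$ \cite{Cun77} is a family of $N$ isometries whose ranges split a Hilbert space. Such families occur in wavelet theory, in harmonic analysis on fractals and in quantum spin chains, and one would like invariants that decide when two irreducible families are unitarily equivalent.

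The general results on this problem say how hard it is. By Glimm's theorem \cite{Gli61}, the irreducible representations of a separable $C^*$-algebra that is not of type I cannot be classified by real numbers. They cannot be classified by countable structures either \cite{KLP10,Far12}. Following work of Elliott \cite{Ell77} and Thomas \cite{Tho15}, Lupini \cite{Lup26} recently proved that the problem has the same complexity for all nuclear algebras not of type I, and that it is strictly harder for certain other algebras and for the free group $F_\infty$.

Classification theorems are known for special families, such as the permutative \cite{BJ99}, the finitely correlated \cite{BJKW00,BW24} and the purely atomic representations \cite{DHJ15}. Dutkay, Haussermann and Jorgensen \cite{DHJ15} show that an irreducible representation of $\OO_N$ with a non-periodic atom is determined by one infinite word, taken up to shifts and finitely many changes of letters. Von Neumann's criterion for infinite tensor products \cite{vN39} has the same shape, with a convergent series in place of a finite set of changes. In both cases the invariant is a sequence, and equivalence means that two sequences differ negligibly.

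We prove that \emph{all} irreducible representations have a classification of this shape. Let $\K_N=\bz_N^{\bn}$ be the Cantor group. We construct a subgroup $G$ of $\K_N$, Polish in a topology of its own, and a Borel map $W$ from irreducible representations to infinite words, such that
$$\pi\cong\pi'\quad\Longleftrightarrow\quad W(\pi)-W(\pi')\in G .$$
This is Theorem \ref{main}. It holds for $\OO_N$ and, with the same $G$, for every separable $C^*$-algebra. No nuclearity is needed.

The point is that $G$ is commutative. Equivalence of pure states is the orbit relation of the unitary group of the algebra, and we know of no earlier upper bound by a commutative group that covers all irreducible representations of an algebra not of type I. Quotients such as $\K_N/G$ are the abelian groups with a Polish cover of \cite{BLP}, the setting for classification by homological invariants. Many natural problems are provably out of their reach \cite{AP21}. One of these is the classification of the reducible representations of $\OO_N$ (Proposition \ref{reducible}).

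The closest earlier work concerns equivalence relations with countable classes. Allison \cite{All23} used free Banach spaces to show that the treeable ones are classifiable by abelian Polish groups. He asked whether abelian groups classify everything that groups with a two-sided invariant metric do; unitary groups of $C^*$-algebras are basic examples of the latter. Frisch and Shinko \cite{FS24} have announced that all countable Borel equivalence relations are classifiable by abelian groups. Like Allison, we use a norm of Graev type on a group of formal differences. The new difficulty is that our classes are connected and turbulent. Infinitely many small displacements can add up to a change of representation, and we must show that this never happens inside $G$.

In section 2 we state the main theorem and reduce it to a statement about pure states. In section 3 we encode pure states by chains of projections, which take over the role of the cylinder projections $S_IS_I^*$ of an atomic representation. The analytic input is the excision theorem of Akemann, Anderson and Pedersen \cite{AAP86}. Section 4 contains the main step, Theorem \ref{merge}: two nearby chains can be merged by a local rewriting rule, similar to a sliding block code, which moves every other chain only slightly. In section 5 we define $G$ and complete the proof. Section 6 treats atomic representations, groups, operators, factor representations and reducible representations.

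{\bf Conventions:} For pure states, $\omega\sim\omega'$ means that the GNS representations are equivalent. We often suppress a representation and write $s\xi$ for $\pi(s)\xi$. All constants implied by $O(\cdot)$ are absolute.

\section{Representations and the Cantor group}

In \cite{DHJ15} the Cantor group carries the projection valued measure of a representation. Here it carries the invariants themselves, and its addition is used to compare them.

\begin{definition}
Fix $N\geq2$. The {\it Cantor group} $\K_N=\bz_N^{\bn}$ is the compact group of infinite words, with letterwise addition. A Borel subgroup of $\K_N$ is {\it Polishable} if it has a Polish group topology for which the inclusion into $\K_N$ is continuous.
\end{definition}

\begin{definition}
For a separable $C^*$-algebra $A$, let $\Irr(A)$ be the set of irreducible representations of $A$ on the spaces $\bc^n$ and $\ell^2$, with the standard Borel structure generated by the matrix coefficients. Its quotient by unitary equivalence is the {\it dual} $\widehat A$, and the quotient $\sigma$-algebra is the {\it Mackey Borel structure}.
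\end{definition}

\begin{theorem}\label{main}
There is a Polishable subgroup $G$ of $\K_N$, in which the finitely supported words are dense, with the following property. For every separable $C^*$-algebra $A$, and in particular for $A=\OO_N$, there is a Borel map $W:\Irr(A)\to\K_N$ such that $\pi$ and $\pi'$ are unitarily equivalent if and only if $W(\pi)-W(\pi')\in G$.
\end{theorem}

\begin{corollary}\label{cormain}
Let $A$ be a separable $C^*$-algebra.
\begin{enumerate}
\item The dual $\widehat A$, with its Mackey Borel structure, is isomorphic to a Borel subset of the abelian group $\K_N/G$. A representation can be recovered, up to equivalence, by a Borel map from any word in its coset.
\item Unitary equivalence on $\Irr(A)$ is Borel reducible to the orbit relation of an action of $\ell^1$, and to that of an action of the unitary group of $L^\infty[0,1]$.
\end{enumerate}
\end{corollary}

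\begin{proof}
Suppose a Borel orbit relation of a Polish group is Borel reduced to a Borel equivalence relation. Then the saturated image of each invariant Borel set is Borel, and the reduction has a Borel inverse up to equivalence \cite[Section 2]{Lup26}. This gives (1). Every orbit relation of an abelian Polish group is Borel reducible to one of $\ell^1$ and to one of $L^0([0,1],\bt)$ \cite[Section 4]{GP03}. This gives (2).
\end{proof}

The unitization of a separable $C^*$-algebra is a quotient of $C^*(F_\infty)$. Composition with a quotient map is Borel, and it preserves irreducibility, equivalence and inequivalence. So it is enough to construct $G$ and $W$ for one given unital separable algebra $A$, and then to take $A=C^*(F_\infty)$. We first enlarge $A$ so that it has enough projections.

\begin{lemma}\label{enlarge}
There are a separable $C^*$-algebra $B$ with $A\subset B\subset A^{**}$ and a countable set $\Pj$ of non-zero projections in $B$ with the following properties.
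\begin{enumerate}
\item There is a Borel map $\pi\mapsto\omega_\pi$ from $\Irr(A)$ to the pure states of $B$ such that $\pi\cong\pi'$ if and only if $\omega_\pi\sim\omega_{\pi'}$.
\item For every pure state $\omega$ of $B$, every finite $F\subset B$ and every $\epsilon>0$, some $p\in\Pj$ satisfies $\omega(p)>1-\epsilon$ and $\|psp-\omega(s)p\|<\epsilon$ for all $s\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator function of $[1/2,1]$, and let $B_0=A$. Given $B_n$, choose a countable dense set $D_n$ of positive contractions in $B_n$. Let $B_{n+1}\subset A^{**}$ be generated by $B_n$ and the projections $\chi(h)$, $h\in D_n$. Let $B$ be the closure of $\bigcup_nB_n$, and let $\Pj$ consist of the non-zero projections that were added.

Extend $\pi\in\Irr(A)$ normally to $A^{**}$ and restrict it to $B$. The resulting representation $\bar\pi$ is irreducible, and the extension does not change intertwiners. Since $\bar\pi(\chi(h))=\chi(\bar\pi(h))$, and $\chi$ is a bounded pointwise limit of continuous functions, $\bar\pi$ is a Borel function of $\pi$. Let $\omega_\pi$ be the state of the first basis vector. This proves (1).

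For (2), take $\epsilon<1$. By the excision theorem \cite{AAP86} there is a positive contraction $h\in B$ with $\omega(h)=1$ and $\|h(s-\omega(s))h\|<\epsilon/4$ for $s\in F$. After a small perturbation we have $h\in\bigcup_nD_n$, the same strict inequalities, and $\omega(h)>1-\epsilon/2$. Put $p=\chi(h)$. Then $1-p\leq2(1-h)$, and $p=hf=fh$ for some $f$ with $\|f\|\leq2$. Both estimates follow.
\end{proof}

From now on $B$ and $\Pj$ are fixed, and the task is to classify the pure states of $B$.

\section{Chains of projections}

An atomic state of $\OO_N$ is determined by a decreasing sequence of cylinder projections. Every pure state has a similar description. We arrange it as a sequence of symbols from a countable alphabet, in such a way that a finite stretch of symbols taken from one state can be inserted into the description of another.

\begin{definition}
List the elements of $\Pj$, together with a countable dense set of unitaries of $B$, as $s_1,s_2,\dots$. If $s\in B$ and $0$ is not an accumulation point of the spectrum of $s^*s$, let $\pol(s)\in B$ be the partial isometry in the polar decomposition of $s$. Let $\Sg$ be the smallest set that contains $1$ and all $s_i$ and is closed under products, adjoints and $\pol$. It is a countable set of contractions with dense linear span.

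The {\it complexity} $|s|$ of $s\in\Sg$ is the least cost of a formula for $s$. Each occurrence of $s_i$ costs $i$, each use of $\pol$ costs $1$, and products, adjoints and the unit are free. Only finitely many elements have a given complexity.
\end{definition}

For each $p\in\Pj$ fix a state $\phi_p$ with $\phi_p(p)=1$. Fix also a large absolute constant $a_*$. Its only purpose is to make finitely many errors of the form $O(40^{-a})$ small for $a\geq a_*$.

\begin{definition}
A {\it cut} is a triple $c=(a_c,p_c,b_c)$, with integers $a_*\leq a_c\leq b_c$ and a projection $p_c\in\Pj$, such that $|p_c|\leq b_c$ and
\begin{equation}\label{cut}
\|p_csp_c-\phi_c(s)p_c\|\leq1000^{-a_c}\qquad(s\in\Sg,\ |s|\leq1000^{a_c}).
\end{equation}
Here $\phi_c=\phi_{p_c}$. We also admit the {\it trivial cut} $(0,1,0)$. We think of $c$ as occupying the interval $[a_c,b_c]$. We write $c<e$ if $b_c<a_e$, and $c\leq e$ if $c<e$ or $c=e$. For a non-trivial cut $c$, the notation $X\approx_cY$ means $\|X-Y\|=O(40^{-a_c})$.

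A {\it block} from $c$ to $e$ is a triple $(c,g,e)$ with $c<e$, $g\in\Sg$ and $p_cg=g$, whose {\it weight} $\mu=\phi_e(g^*g)$ is positive and whose {\it size} $\max\{|g|,1/\mu\}$ is at most $25^{a_e}$.
\end{definition}

For a block, \eqref{cut} gives $\|\mu^{-1}p_eg^*gp_e-p_e\|\leq40^{-a_e}$. Hence the block has a partial isometry $v=\pol(gp_e)\in\Sg$, and
\begin{equation}\label{block}
v^*v=p_e,\qquad vv^*\leq p_c,\qquad v\approx_e\mu^{-1/2}gp_e .
\end{equation}

\begin{definition}
A {\it chain} $x$ is a sequence of blocks $(c_{j-1},g_j,c_j)$, $j\geq1$, where $c_0$ is the trivial cut. Note that $a_{c_j}\geq j$. A {\it segment} of $x$ is a string of consecutive blocks. If $v_j$ is the partial isometry of the $j$-th block and $c=c_j$, put
$$u_c^x=v_1v_2\cdots v_j,\qquad k_c^x=u_c^x(u_c^x)^* .$$
Then $(u_c^x)^*u_c^x=p_c$, and the projections $k_c^x$ are non-zero and decrease along the chain.

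For an integer $r\geq0$, let $M_r(a)=5^{\,a+\max(a-r,0)}$. Let $\Ch_r$ be the set of chains in which every block $(c,g,e)$ has size at most $M_r(a_e)$. Thus $\Ch_0$ is the set of all chains, and $\Ch_r\subset\Ch_{r-1}$. The set $\Ch_\infty=\bigcap_r\Ch_r$ is defined by the bound $5^{a_e}$.
\end{definition}

We have $M_r(a+1)\geq5M_r(a)$, and $M_{r-1}(a)=5M_r(a)$ when $a\geq r$. The partial isometry of a block $(c,g,e)$ has complexity at most $|g|+b_e+1$. Summing over the blocks, we get for every cut $c$ of a chain $x\in\Ch_r$
\begin{equation}\label{prefix}
|u_c^x|\leq\tfrac14M_r(a)+a^2\leq M_r(a)\qquad(a>b_c,\ a\geq a_*).
\end{equation}

\begin{lemma}\label{state}
For each chain $x$ there is a unique state $\omega_x$ of $B$ that takes the value $1$ on all the projections $k_c^x$. This state is pure. Moreover:
\begin{enumerate}
\item Let $e$ be a non-trivial cut of both $x$ and $y$, and let $|s|\leq100^{a_e}$. Then $(u_e^x)^*su_e^y\approx_e\alpha p_e$ for some scalar $\alpha$. If $x=y$ we can take $\alpha=\omega_x(s)$.
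\item If $x$ and $y$ have the same blocks after a common cut $c$, then $\omega_y=\omega_x(\rho^*\cdot\rho)$, where $\rho=u_c^y(u_c^x)^*$.
\item If chains $x_n$ share longer and longer initial segments with $x$, then $\omega_{x_n}\to\omega_x$ weak$^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(c,g,e)$ be the block of $x$ that ends at $e$, let $\mu$ be its weight, and put $\hat u=u_c^xg$. By \eqref{block} and \eqref{prefix}, $u_e^x\approx_e\mu^{-1/2}\hat up_e$ and $|\hat u|\leq2\cdot25^{a_e}$. Define $\mu'$ and $\hat u'$ in the same way for $y$. Then
$$(u_e^x)^*su_e^y\approx_e(\mu\mu')^{-1/2}\,p_e\hat u^*s\hat u'p_e .$$
Since $|\hat u^*s\hat u'|\leq1000^{a_e}$ and $(\mu\mu')^{-1/2}\leq25^{a_e}$, the first part of (1) follows from \eqref{cut}.

For $x=y$ we get $k_e^xsk_e^x\approx_e\alpha k_e^x$. So every state $\psi$ with $\psi(k_e^x)=1$ satisfies $\psi(s)\approx_e\alpha$. The states that are $1$ on all $k_c^x$ form a non-empty closed face of the state space. We have just seen that they agree on $\Sg$. Hence the face is a single pure state, and (1) is proved.

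In (2), $\rho^*\rho=k_c^x$ and $\rho^*k_e^y\rho=k_e^x$ for all cuts $e\geq c$. So (2) follows from uniqueness. In (3), every weak$^*$ cluster point is $1$ on all $k_c^x$.
\end{proof}

Call a chain {\it standard} if $g_j=p_{c_{j-1}}$ for all $j$ and all its weights are at least $1/2$. A standard chain $x$ belongs to $\Ch_\infty$. Its $j$-th partial isometry has complexity at most $2b_{c_j}+1$, so
\begin{equation}\label{prefixst}
|u_c^x|\leq a^2\qquad(a>b_c).
\end{equation}

\begin{proposition}\label{standard}
There is a Borel map that assigns to each pure state $\omega$ of $B$ a standard chain $x$ with $\omega_x\sim\omega$.
\end{proposition}

\begin{proof}
We choose cuts $c_j=(a_j,p_j,b_j)$ recursively. Let $a_j=\max\{a_*,b_{j-1}+1\}$ and $\theta_j=\frac12\,1000^{-a_j}$. By Lemma \ref{enlarge} there is a first $p_j\in\Pj$ such that
$$\omega(p_j)>1-\theta_j,\qquad\|p_jsp_j-\omega(s)p_j\|<\theta_j\quad(|s|\leq1000^{a_j}).$$
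Let $b_j=\max\{a_j,|p_j|\}$. These choices are Borel in $\omega$. We have $|\phi_{p_j}(s)-\omega(s)|<\theta_j$ for the same $s$, so $c_j$ is a cut. The weight of $(c_{j-1},p_{j-1},c_j)$ is at least $1-\theta_{j-1}-\theta_j$, where $\theta_0=0$. So we obtain a standard chain $x$.

Let $\xi$ be the GNS vector of $\omega$. Then $\|p_j\xi-\xi\|^2<\theta_j$, and \eqref{block} gives $\sum_j\|v_j\xi-\xi\|<\infty$. Therefore the vectors $u_{c_j}^x\xi$ converge. Their limit is a unit vector fixed by all $k_c^x$, so its state is $\omega_x$.
\end{proof}

\section{Splicing}

When two states are close in norm, we can leave the chain of one, follow the chain of the other for a while, and return. The key fact is that any number of such detours together cost little, because their costs form a telescoping sum. We begin with the block that passes from one chain to the other.

\begin{lemma}\label{bridge}
Let $c$ be a cut of a chain $x$, and let $(e^-,g',e)$ be a block of a chain $z$, of weight $\mu'$, with $c<e$. Let $s\in\Sg$ satisfy $|s|\leq25^{a_e}$ and $\lambda:=\omega_z(s^*k_c^xs)\geq3/4$. Put
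$$g=(u_c^x)^*\,s\,u_{e^-}^z\,g' .$$
Then $p_cg=g$ and $\phi_e(g^*g)\geq\mu'/2$. If $(c,g,e)$ satisfies the size bound for a block, then its partial isometry satisfies $v\approx_e\lambda^{-1/2}(u_c^x)^*su_e^z$.
\end{lemma}

\begin{proof}
By \eqref{block}, $\mu'^{-1/2}gp_e\approx_e(u_c^x)^*su_e^z$. By \eqref{prefix}, $|s^*k_c^xs|\leq100^{a_e}$. So Lemma \ref{state}(1) gives
$$\mu'^{-1}p_eg^*gp_e\approx_e(u_e^z)^*s^*k_c^xs\,u_e^z\approx_e\lambda p_e .$$
Applying $\phi_e$, we get $\phi_e(g^*g)/\mu'\approx_e\lambda$. The assertions follow from this and \eqref{block}.
\end{proof}

Now let $1\leq r\leq K$, and let $x,z\in\Ch_r$ satisfy $\|\omega_x-\omega_z\|\leq\delta\leq1/4$. For cuts $c$ of $x$ and $e$ of $z$, put
$$\lambda_c=\omega_z(k_c^x),\qquad\lambda'_e=\omega_x(k_e^z).$$
These numbers lie in $[1-\delta,1]$, and they decrease along the two chains.

\begin{definition}
Let $c$ be a cut of $x$ and $e$ a cut of $z$, with $c\leq e$ and $a_c\geq K$. If $c<e$, the {\it bridge} from $c$ to $e$ is the triple $(c,g,e)$ of Lemma \ref{bridge} with $s=1$. By \eqref{prefix}, its size is at most $5M_r(a_e)=M_{r-1}(a_e)$, so it is a block. Let $v_{ce}$ be its partial isometry. If $c=e$, the bridge is empty and $v_{ce}=p_c$. Bridges from $z$ to $x$ are defined by exchanging the two chains.

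Let $c<c'$ be cuts of $x$ with $a_c\geq K$, and let $e,e'$ be cuts of $z$ with $c\leq e\leq e'\leq c'$. The corresponding {\it detour through $z$} consists of the bridge from $c$ to $e$, the segment of $z$ from $e$ to $e'$, and the bridge from $e'$ to $c'$. An {\it infinite detour} consists of the bridge from $c$ to $e$ and all blocks of $z$ after $e$.
\end{definition}

For $c\leq e$ as in this definition, there is a scalar $\theta$ with $|\theta|=1$ such that
\begin{equation}\label{bridgeest}
(u_e^z)^*k_c^xu_e^z\approx_e\lambda_cp_e,\qquad v_{ce}\approx_e\theta\lambda_c^{-1/2}(u_c^x)^*u_e^z .
\end{equation}
For $c<e$ this was shown above. For $c=e$, Lemma \ref{state}(1) gives $(u_c^x)^*u_c^z\approx_c\alpha p_c$. Then $\lambda_c=\omega_z(k_c^zk_c^xk_c^z)\approx_c|\alpha|^2$, and \eqref{bridgeest} follows. As a consequence,
\begin{equation}\label{interlace}
\lambda'_e=\omega_x(k_c^xk_e^zk_c^x)\leq\|k_c^xu_e^z\|^2\leq\lambda_c+O(40^{-a_e}).
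\end{equation}
The same estimates hold with $x$ and $z$ exchanged.

\begin{proposition}\label{detours}
Let $w\in\Ch_r$. Consider a finite or infinite family of non-overlapping segments of $w$, the last of which may be infinite. Suppose that each of them is also a segment of $x$ and starts at a cut $c$ with $a_c\geq K$. Let $\tilde w$ be obtained by replacing each of them with a detour through $z$ that has the same ends. Then $\tilde w\in\Ch_{r-1}$ and
$$\|\omega_w-\omega_{\tilde w}\|=O\bigl(\sqrt{\delta+2^{-K}}\,\bigr).$$
\end{proposition}

\begin{proof}
The new blocks are bridges or blocks of $z$, so $\tilde w\in\Ch_{r-1}$. The norm is weak$^*$ lower semicontinuous, and an infinite detour shares arbitrarily long initial segments with finite ones. By Lemma \ref{state}(3), we may therefore assume that there are finitely many detours, all finite.

Consider one of them, given by $c\leq e\leq e'\leq c'$. The product of the partial isometries along the old segment is $q=(u_c^x)^*u_{c'}^x$. By \eqref{bridgeest}, the product along the detour is
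$$\tilde q=v_{ce}\,(u_e^z)^*u_{e'}^z\,v_{e'c'}\approx_c\theta\,(\lambda_c\lambda'_{e'})^{-1/2}\,(u_c^x)^*k_{e'}^zu_{c'}^x ,$$
where $|\theta|=1$. Since $k_c^xu_{c'}^x=u_{c'}^x$, we get
$$q^*\tilde q\approx_c\theta\,(\lambda_c\lambda'_{e'})^{-1/2}\,(u_{c'}^x)^*k_{e'}^zu_{c'}^x\approx_c\theta\,(\lambda'_{e'}/\lambda_c)^{1/2}\,p_{c'} .$$
By \eqref{interlace} with the chains exchanged, $\lambda'_{e'}\geq\lambda_{c'}-O(40^{-a_c})$. Also $\|q^*\tilde q\|\leq1$ and $\lambda_c\geq3/4$. Hence $q^*\tilde q\approx_c\beta p_{c'}$ for a scalar $\beta$ with
\begin{equation}\label{beta}
0\leq1-|\beta|\leq2(\lambda_c-\lambda_{c'})+O(40^{-a_c}).
\end{equation}

The replaced segments are non-overlapping segments of $x$, and $\lambda$ decreases along $x$. So the differences $\lambda_c-\lambda_{c'}$ have sum at most $\delta$. The errors have sum $O(2^{-K})$, since the numbers $a_c$ are distinct and at least $K$.

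Let $f$ be the cut at which the last detour ends. We compute $(u_f^w)^*u_f^{\tilde w}$ segment by segment, starting from the trivial cut. An unchanged segment carries the projection of its first cut to the projection of its last cut. A detour does the same up to its factor $\beta$ and its error. Thus
$$\|(u_f^w)^*u_f^{\tilde w}-\gamma p_f\|=O(2^{-K}),\qquad1-|\gamma|\leq2\delta+O(2^{-K}),$$
where $\gamma$ is the product of the numbers $\beta$.

Let $\xi$ be the GNS vector of $\omega_w$, and let $\rho=u_f^{\tilde w}(u_f^w)^*$. By Lemma \ref{state}(2), $\omega_{\tilde w}$ is the state of the unit vector $\rho\xi$. Since $k_f^w\xi=\xi$, we have $|\langle\rho\xi,\xi\rangle-\gamma|=O(2^{-K})$. The estimate now follows from $\|\omega_w-\omega_{\tilde w}\|^2\leq4(1-|\langle\rho\xi,\xi\rangle|^2)$.
\end{proof}

We use detours to rewrite all chains at once. It will be important that two chains which agree near some place still agree there afterwards.

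\begin{definition}
A finite segment has {\it depth} at least $R$ at the integer $t$ if at least $R$ of its cuts satisfy $b_c\leq t$ and at least $R$ of its cuts satisfy $a_c>t$. A common segment of two chains $w,w'$ is {\it aligned up to $K$} if, for every $i\leq K$, a block of the segment is the $i$-th block of $w$ exactly when it is the $i$-th block of $w'$.
\end{definition}

\begin{theorem}\label{merge}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $3\leq r\leq K$ and $K\geq1/\delta$. Suppose that $x,y\in\Ch_r$ have the same first $K$ blocks and that $\|\omega_x-\omega_y\|\leq\delta$. Then there is a map $\tau:\Ch_r\to\Ch_{r-3}$ such that:
\begin{enumerate}
\item $\tau x=\tau y$.
\item For every $w\in\Ch_r$, the chains $w$ and $\tau w$ have the same first $K$ blocks, and $\|\omega_w-\omega_{\tau w}\|\leq\epsilon$.
\item Suppose that $w,w'$ share a segment, aligned up to $K$, of depth at least $R\geq96$ at $t$. Then $\tau w,\tau w'$ share a segment, aligned up to $K$, of depth at least $R/16$ at $t$.
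\end{enumerate}
\end{theorem}

The proof needs one more construction. Say that $z$ {\it refines} $x$ if for each cut $c$ of $x$ there is a cut $e$ of $z$ with $a_c\leq b_e\leq b_c$. In that case:
\begin{equation}\label{four}
\begin{gathered}
\text{if $c_1<c_2<c_3<c_4$ are cuts of $x$,}\\
\text{then $c_1<e<c_4$ for some cut $e$ of $z$.}
\end{gathered}
\end{equation}
Indeed, let $e_2,e_3$ correspond to $c_2,c_3$. Then $e_2<e_3$, so $a_{e_3}>b_{e_2}\geq a_{c_2}>b_{c_1}$. Also $b_{e_3}\leq b_{c_3}<a_{c_4}$.

\begin{definition}
Let $x,z\in\Ch_r$ be as in Proposition \ref{detours}. Suppose in addition that $z$ refines $x$ and that the two chains have the same first $K$ blocks. We define $\sigma=\sigma_{x,z}:\Ch_r\to\Ch_{r-1}$ as follows.

A block of $w$ is {\it marked} if it is a block of $x$ and is not among the first $K$ blocks of $w$. A {\it run} is a maximal string of consecutive marked blocks; it is a segment of $x$. Replace each finite run, from $c$ to $c'$, by the detour that uses the first and the last cut $e$ of $z$ with $c\leq e\leq c'$. If there is no such cut, leave the run unchanged; by \eqref{four}, it then has at most two blocks. Replace an infinite run from $c$ by the infinite detour that uses the first cut $e\geq c$ of $z$. The result is $\sigma w$.
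\end{definition}

Proposition \ref{detours} applies to $w$ and $\sigma w$. The first $K$ blocks are unchanged, and every cut of $\sigma w$ is a cut of $w$ or of $z$. Moreover
\begin{equation}\label{fix}
\sigma x=\sigma z=z .
\end{equation}
Indeed, $x$ has a single run, which starts at a cut of $z$, and each run of $z$ is replaced by itself.

\begin{lemma}\label{local}
Suppose that $w,w'\in\Ch_r$ share a segment, aligned up to $K$, of depth at least $R\geq24$ at $t$. Then $\sigma w,\sigma w'$ share a segment, aligned up to $K$, of depth at least $R/4$ at $t$.
\end{lemma}

\begin{proof}
Let $c_0<\dots<c_L$ be the cuts of the common segment. By alignment, the same blocks of it are marked in $w$ and in $w'$. We claim that $\sigma w$ and $\sigma w'$ have the same cuts $f$ with $c_3<f<c_{L-3}$, and the same blocks between these cuts.

Unmarked blocks are kept in both chains. A run with both ends among $c_1,\dots,c_{L-1}$ is a run of both chains, and is treated in the same way in both. Any other run that contains a block between $c_3$ and $c_{L-3}$ reaches $c_0$ or $c_L$. It has at least three blocks inside the common segment, so it is replaced by a detour in both chains. The cuts of that detour are the ends of the run and all cuts of $z$ between them, and each of its blocks is determined by its two cuts. So the part of the detour strictly between $c_0$ and $c_L$ does not depend on how far the run extends beyond the segment. This proves the claim.

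Next, there is a cut of $\sigma w$ strictly between $c_i$ and $c_{i+3}$, for every $i$. If $c_{i+1}$ or $c_{i+2}$ is not interior to a run, that cut survives. Otherwise the three blocks are marked, and \eqref{four} provides a cut of the detour. We may take $R$ to be an integer. Then the new common segment has at least $\lfloor(R-4)/3\rfloor\geq R/4$ cuts on each side of $t$.

Finally, suppose that a block of the new segment is the $i$-th block of $\sigma w$, with $i\leq K$. Then it is the $i$-th block of $w$, and it lies in the old segment. So it is the $i$-th block of $w'$, and hence of $\sigma w'$. The converse is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{merge}]
We first build a chain $z$ that refines both $x$ and $y$. Start with their common cuts $c_0,\dots,c_K$, and give $c_K$ the colour $x$. Given the last chosen cut, consider the first cut of $x$ after it and the first cut of $y$ after it. Choose the one with the smaller right endpoint $b$, preferring $x$ in a tie, and colour it by the chain it came from.

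Two consecutive chosen cuts of the same colour are consecutive in the chain of that colour. So the chosen cuts are the cuts of a chain $z$ obtained from $x$ by detours through $y$, one for each maximal string of cuts coloured $y$. By Proposition \ref{detours}, $z\in\Ch_{r-1}$.

Let $c>c_K$ be a cut of $x$ or $y$. Let $f$ be the last chosen cut with $f<c$, and let $f'$ be the next chosen cut. Then $b_{f'}\leq b_c$ by the rule of choice, and $b_{f'}\geq a_c$ by the choice of $f$. Hence $z$ refines $x$ and $y$.

Let $\sigma=\sigma_{x,z}:\Ch_{r-1}\to\Ch_{r-2}$ and $y_1=\sigma y$. The cuts of $y_1$ are cuts of $y$ or of $z$, so $z$ refines $y_1$. Let $\sigma'=\sigma_{y_1,z}:\Ch_{r-2}\to\Ch_{r-3}$, and put $\tau=\sigma'\sigma$.

By Proposition \ref{detours}, each of the following tends to $0$ with $\delta$, uniformly in all other data:
$$\|\omega_x-\omega_z\|,\qquad\sup_w\|\omega_w-\omega_{\sigma w}\|,\qquad\|\omega_{y_1}-\omega_z\|,\qquad\sup_w\|\omega_w-\omega_{\sigma'w}\| .$$
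So for small $\delta$ the maps $\sigma$ and $\sigma'$ are defined, and (2) holds. By \eqref{fix}, $\tau x=\sigma'z=z=\sigma'y_1=\tau y$. Finally, (3) is Lemma \ref{local} applied twice.
\end{proof}

\section{The classification}

The word of a chain will record, for each integer $t$, a long segment of the chain around $t$. The group $G$ will consist of convergent sums of differences between the words of very close chains. Such a sum may use different pairs of chains at different places. Theorem \ref{merge} lets us remove the pairs one at a time.

Put $\epsilon_0=1/4$ and $K_0=1$. Given $\epsilon_{n-1}$ and $K_{n-1}$, let $\delta_n$ be the number provided by Theorem \ref{merge} for $\epsilon=\epsilon_{n-1}/4$. Choose $\epsilon_n>0$ and an integer $K_n$ with
\begin{equation}\label{constants}
\epsilon_n\leq\tfrac12\min\{\delta_n,\epsilon_{n-1}\},\qquad K_n\geq\max\{1000K_{n-1},1/\delta_n\}.
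\end{equation}

\begin{definition}
Let $x$ be a chain with cuts $c_0,c_1,\dots$, and let $t\geq0$ be an integer, which we call a {\it time}. Let $j$ be the largest index with $b_{c_j}\leq t$; thus $j\leq t$. The {\it window} $\win_t(x)$ consists of the number $j$ and the segment of $x$ from $c_{\lceil j/2\rceil}$ to $c_{2j+2}$. This segment has depth at least $(j+1)/2$ at $t$.

The set $D$ of all pairs $(t,\win_t(x))$, with $t\geq0$ and $x\in\Ch_\infty$, is countably infinite. We identify $\K_N$ with $\bz_N^D$. For $x\in\Ch_\infty$, let $J(x)\in\K_N$ be the indicator function of $\{(t,\win_t(x)):t\geq0\}$.
\end{definition}

\begin{definition}
For $n\geq1$, let $V_n$ be the set of differences $J(x)-J(y)$, where $x,y\in\Ch_\infty$ have the same first $K_n$ blocks and $\|\omega_x-\omega_y\|\leq\epsilon_n$. The sets $V_n$ are symmetric and decreasing. The elements of $V_n$ vanish at all times $t$ with $2t+2\leq K_n$.

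An {\it expansion} of $v\in\K_N$ is a finite or infinite sum, equal to $v$, of finite total cost. Each term is either $\pm1_{\{d\}}$ with $d\in D$, at cost $1$, or an element of some $V_n$, at cost $1/n$. Finite total cost implies that each coordinate receives only finitely many non-zero terms. Let $\|v\|\in[0,\infty]$ be the infimum of the costs of the expansions of $v$.

Let $G$ be the set of all $v\in\K_N$ such that $\inf_f\|v-f\|=0$, where $f$ ranges over the finitely supported words.
\end{definition}

\begin{lemma}\label{polish}
$G$ is a Polishable subgroup of $\K_N$, and the finitely supported words are dense in it.
\end{lemma}

\begin{proof}
The function $\|\cdot\|$ is symmetric and subadditive. If $\|v\|<1/n$, then $v$ vanishes at all times $t$ with $2t+2\leq K_n$. So $\|v-v'\|$ is an invariant metric on the group $H=\{v:\|v\|<\infty\}$, and the inclusion of $H$ into $\K_N$ is continuous. If $\sum_i\|v_i\|<\infty$, then concatenating expansions shows that $\sum_iv_i$ converges in $H$. Hence $H$ is complete. The group $G$ is the closure in $H$ of a countable subgroup, so it is Polish. It is Borel in $\K_N$ by the Lusin--Souslin theorem \cite[15.1]{Kec95}.
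\end{proof}

\begin{proposition}\label{easy}
If $x,y$ are standard chains and $\omega_x\sim\omega_y$, then $J(x)-J(y)\in G$.
\end{proposition}

\begin{proof}
Let $c_m$ and $e_m$ be the cuts of $x$ and $y$. For each $m\geq1$ we have $c_{m-1}<e_m$ or $e_{m-1}<c_m$. Otherwise
$$b_{c_{m-1}}\geq a_{e_m}>b_{e_{m-1}}\geq a_{c_m}>b_{c_{m-1}}.$$
Exchanging $x$ and $y$ if necessary, we may assume that $c_{m-1}<e_m$ for infinitely many $m$.

Fix $n\geq1$. Let $\xi,\eta$ be unit vectors for $\omega_x,\omega_y$ in the same irreducible representation. By Kadison's transitivity theorem, there is a unitary $s\in\Sg$ with $\|s\eta-\xi\|<\epsilon_n/10$. Take a large $m$ with $c:=c_{m-1}<e:=e_m$. Apply Lemma \ref{bridge} to $x$, to $z=y$ and to $s$. Here
$$\lambda=\|k_c^xs\eta\|^2\geq3/4,\qquad\text{because}\qquad\|k_c^xs\eta-\xi\|<\epsilon_n/10 .$$
The resulting triple $(c,g,e)$ has weight at least $1/4$. By \eqref{prefixst}, $|g|\leq2a_e^2+a_e+|s|$. So for large $m$ it is a block of size at most $5^{a_e}$. Let $v$ be its partial isometry.

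Let $y'\in\Ch_\infty$ consist of the first $m-1$ blocks of $x$, this block, and the blocks of $y$ after $e$. By Lemma \ref{state}(2), $\omega_{y'}$ is the state of the vector
$$u_c^xv(u_e^y)^*\eta\approx_e\lambda^{-1/2}k_c^xs\eta .$$
The right side is within $\epsilon_n/5$ of $\xi$. So for large $m$ we have $\|\omega_x-\omega_{y'}\|\leq\epsilon_n$ and $J(x)-J(y')\in V_n$.

The chains $y$ and $y'$ have the same $i$-th block for all $i>m$. Hence their windows agree at all large times, and $f=J(y')-J(y)$ is finitely supported. We have shown that $\|J(x)-J(y)-f\|\leq1/n$.
\end{proof}

\begin{theorem}\label{hard}
If $x,y\in\Ch_\infty$ and $J(x)-J(y)\in G$, then $\omega_x\sim\omega_y$.
\end{theorem}

\begin{proof}
There is a finitely supported $f$ such that $J(x)-J(y)-f$ has an expansion of cost less than $1$. Its terms lie in sets $V_{n_1},V_{n_2},\dots$, and we order them so that $n_1\leq n_2\leq\cdots$. Then $l/n_l<1$, so the $l$-th term lies in $V_l$. Adding zero terms if necessary, we get
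\begin{equation}\label{sum}
J(x)-J(y)-f=\sum_{l\geq1}\bigl(J(x_l)-J(y_l)\bigr),
\end{equation}
where $x_l,y_l\in\Ch_\infty$ have the same first $K_l$ blocks and $\|\omega_{x_l}-\omega_{y_l}\|\leq\epsilon_l$. Choose $t_0$ so that $f$ vanishes at all times $t\geq t_0$. Fix $T\geq t_0$, and choose $L$ with $K_L\geq2T+2$. The terms with $l>L$ vanish at all times $t\leq T$.

{\it Step 1: the windows are connected.} Let $t_0\leq t\leq T$. Consider the graph whose vertices are the windows at time $t$ and whose edges are the pairs $\{\win_t(x_l),\win_t(y_l)\}$, $l\leq L$. Add the coordinates of \eqref{sum} over the connected component of $\win_t(x)$. Each term on the right contributes $0$. Since $1\neq0$ in $\bz_N$, the window $\win_t(y)$ lies in the same component.

{\it Step 2: merging the pairs.} We define maps $\tau_l:\Ch_{3l}\to\Ch_{3l-3}$ for $l=L,L-1,\dots,1$, in this order. Apply $\tau_L,\dots,\tau_{l+1}$ to $x_l$ and $y_l$. Let $\tau_l$ be the map given by Theorem \ref{merge} for the two resulting chains, with $r=3l$, $K=K_l$ and $\epsilon=\epsilon_{l-1}/4$.

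We check that the theorem applies. The earlier maps keep the first $K_l$ blocks of every chain. They move every state by at most $\sum_{i>l}\epsilon_{i-1}/4\leq\epsilon_l/2$. So the two resulting states are at distance at most $2\epsilon_l\leq\delta_l$. Also $K_l\geq1000^l\geq3l$.

For $w\in\Ch_\infty$ write $\tilde w=\tau_1\tau_2\cdots\tau_Lw$. Then
\begin{equation}\label{after}
\tilde x_l=\tilde y_l\quad(l\leq L),\qquad\|\omega_w-\omega_{\tilde w}\|\leq\epsilon_0/2=1/8 .
\end{equation}

{\it Step 3: local agreement survives.} Define the {\it core} of a chain at $t$ to be its segment from the last cut with $b_c\leq t$ to the first cut with $a_c>t$. We claim that if $w,w'\in\Ch_\infty$ and $\win_t(w)=\win_t(w')$, then $\tilde w$ and $\tilde w'$ have the same core at $t$.

Let $j$ be the number recorded in the window. The chains $w,w'$ share a segment of depth at least $(j+1)/2$ at $t$, and its blocks have the same indices in both chains. A map $\tau_l$ with $K_l\geq2j+2$ changes neither this segment nor these indices. If all the maps are of this kind, we are done. Otherwise let $m\leq L$ be the largest index with $K_m<2j+2$. Then the depth exceeds $1000^m/4$, and
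$$\frac{1000^m}{4\cdot16^{m-1}}\geq96 .$$
Alignment up to $K_l$ implies alignment up to $K_{l-1}$. So Theorem \ref{merge}(3) applies to $\tau_m,\dots,\tau_1$ in turn. It shows that $\tilde w$ and $\tilde w'$ share a segment of depth at least $1$ at $t$. Such a segment contains both cores, and the claim follows.

Combine the claim with Step 1 and \eqref{after}. We find that $\tilde x$ and $\tilde y$ have the same core at every time $t$ with $t_0\leq t\leq T$. Cores at consecutive times overlap. Hence $\tilde x$ and $\tilde y$ share a segment from a cut $c$ with $b_c\leq t_0$ to a cut $e$ with $a_e>T$.

{\it Step 4: passing to the limit.} Put $\rho=u_c^{\tilde y}(u_c^{\tilde x})^*$, so that $u_e^{\tilde y}=\rho u_e^{\tilde x}$. By \eqref{prefix}, the complexity of $\rho$ is bounded in terms of $t_0$ alone. So $\rho$ is the same element for an unbounded set of values of $T$. Let $T\to\infty$ in this set. For fixed $s\in\Sg$ and large $T$, Lemma \ref{state}(1) gives
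$$\omega_{\tilde y}(s)p_e\approx_e(u_e^{\tilde y})^*su_e^{\tilde y}=(u_e^{\tilde x})^*\rho^*s\rho\,u_e^{\tilde x}\approx_e\omega_{\tilde x}(\rho^*s\rho)p_e .$$
Thus the functionals $\omega_{\tilde y}-\omega_{\tilde x}(\rho^*\cdot\rho)$ tend to $0$ weak$^*$. By \eqref{after}, each of them is within $1/4$ in norm of $\omega_y-\omega_x(\rho^*\cdot\rho)$. Therefore
$$\|\omega_y-\omega_x(\rho^*\cdot\rho)\|\leq1/4 .$$
If $\omega_x$ and $\omega_y$ were inequivalent, these two positive functionals would be disjoint, and the norm would be at least $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $W(\pi)=J(x)$, where $x$ is the standard chain that Proposition \ref{standard} assigns to the state $\omega_\pi$ of Lemma \ref{enlarge}. Each coordinate of $J(x)$ depends on finitely many blocks, so $W$ is Borel. Now apply Lemma \ref{polish}, Proposition \ref{easy} and Theorem \ref{hard}.
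\end{proof}

\begin{remark}
The map $W$ and the group $G$ depend on the enumerations we chose, and $G$ is given by generators rather than by a classical summability condition. Some complication is unavoidable. The Polish group $G$ can be neither locally compact nor non-Archimedean, since its cosets would then be classifiable by countable structures, contrary to \cite{KLP10,Far12}. We do not know whether $G$ can be replaced by a separable Banach space of real sequences.
\end{remark}

\section{Examples}

We first compare our construction with the atomic classification. We then apply Theorem \ref{main} to other classification problems, and show that it does not extend to reducible representations.

\subsection{Atomic representations}

\begin{example}
The algebra $A=\OO_N$ has real rank zero \cite{Zha90}. In Lemma \ref{enlarge} we may therefore take $B=A$, and let $\Pj$ be a countable dense set of non-zero projections that contains all $S_IS_I^*$.

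Suppose that an irreducible representation has an atom at a non-periodic word $\gamma$. The atom is one-dimensional \cite[Section 4]{DHJ15}; let $\omega$ be its state. Let $\gamma|n$ be the initial word of length $n$, and put $q_n=S_{\gamma|n}S_{\gamma|n}^*$. For all finite words $I,I'$, non-periodicity gives
$$q_nS_IS_{I'}^*q_n=\omega(S_IS_{I'}^*)\,q_n\qquad\text{for large }n.$$
So a sufficiently sparse subsequence of $(q_n)$ gives a standard chain $x$ with $\omega_x=\omega$, and its projections $k_c^x$ are these cylinder projections. A chain is thus a generalization of the word $\gamma$. Changing an initial segment of the chain corresponds to changing finitely many letters of $\gamma$.
\end{example}

\subsection{Groups and operators}

\begin{corollary}
With the group $G$ of Theorem \ref{main}, each of the following has complete Borel invariants in $\K_N/G$, up to unitary equivalence:
\begin{enumerate}
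\item the irreducible unitary representations of any second countable locally compact group;
\item the irreducible bounded operators on a separable Hilbert space.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Theorem \ref{main} to the group $C^*$-algebra. For (2), the Cayley transforms of the real and imaginary parts of an irreducible operator define an irreducible representation of $F_2$. This assignment is Borel, and it preserves equivalence and inequivalence.
\end{proof}

\begin{remark}
Let a countable group $\Gamma$ act on a compact metric space $X$. The representations of the full crossed product $C(X)\rtimes\Gamma$ on the spaces $\ell^2(\Gamma x)$ are irreducible, and they are equivalent exactly for points in the same orbit. Every countable Borel equivalence relation reduces to such an orbit relation. So Theorem \ref{main} contains the results of \cite{All23,FS24} on classification by abelian groups that were mentioned in the introduction.
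\end{remark}

\subsection{Factor representations}

\begin{corollary}
For every separable unital $C^*$-algebra $A$ there is a Borel map $W'$ from the factor states of $A$ to $\K_N$ such that $\omega$ and $\omega'$ are quasi-equivalent if and only if $W'(\omega)-W'(\omega')\in G$.
\end{corollary}

\begin{proof}
Let $\bar A$ be the conjugate algebra. Woronowicz \cite{Wor72} associates to each factor state $\omega$ a pure state $\omega^\sharp$ of $A\otimes_{\max}\bar A$, its purification. He shows that two factor states are quasi-equivalent exactly when their purifications are equivalent. By \cite{PW75}, the form $a\mapsto\omega^\sharp(a\otimes\bar a)$ is the geometric mean of the forms $\omega(a^*a)$ and $\omega(aa^*)$. Written as an integral of parallel sums, this is
$$\omega^\sharp(a\otimes\bar a)=\frac1\pi\int_0^\infty\inf_{b\in A}\bigl\{t\,\omega((a-b)^*(a-b))+\omega(bb^*)\bigr\}\,t^{-3/2}\,dt .$$
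The infimum can be taken over a countable dense set. By polarization, $\omega\mapsto\omega^\sharp$ is Borel. Compose it with the GNS construction and the map $W$ for $A\otimes_{\max}\bar A$.
\end{proof}

\subsection{Reducible representations}

\begin{proposition}\label{reducible}
Unitary equivalence of all separable representations of $\OO_N$ is not Borel reducible to the orbit relation of any abelian Polish group. This is already so for the purely atomic representations.
\end{proposition}

\begin{proof}
For $z\in\bt$, let $\pi_z$ be the irreducible atomic representation with a cyclic vector $\psi$ such that $S_0\psi=z\psi$. These representations are pairwise inequivalent \cite[Section 4]{DHJ15}. Send a sequence $(z_n)$ to the direct sum of infinitely many copies of each $\pi_{z_n}$. Two sequences give equivalent representations exactly when they enumerate the same set. Equality of countable sets of reals is not Borel reducible to the orbit relation of any Polish group with a complete left-invariant metric \cite[Chapter 17]{Kan08}, and every abelian Polish group has such a metric.
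\end{proof}

\end{document}
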